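# A smooth connecting lemma for area-preserving surface diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a $C^r$-generic area-preserving diffeomorphism of a closed oriented surface, $1\le r\le\infty$, we prove that the transverse homoclinic points of every hyperbolic periodic point are dense in the closures of its stable and unstable manifolds. The same holds generically within each Hamiltonian isotopy class. We deduce the $C^\infty$ closing lemma in every Hamiltonian isotopy class, rational or not, on every such surface other than the torus. On the torus, a generic map in any class has either no periodic points or a dense set of them. The proofs use neither holomorphic curves nor gauge theory.

## 1. Introduction

Let $S$ be a closed connected oriented surface of genus $\gamma$ with an area form $\omega$. A diffeomorphism $f$ is *area-preserving* if $f^*\omega=\omega$. A *saddle* is a hyperbolic periodic point $p$. Its *branches* are the components of $W^s(p)\setminus\{p\}$ and $W^u(p)\setminus\{p\}$. Let $\mathcal H(p)$ be the closure in $S$ of the set of transverse homoclinic points of $p$.

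Poincaré conjectured that, generically, periodic points are dense and the homoclinic points of a saddle are dense in its invariant manifolds; see [X1, §10].

### Previous results

**Homoclinic points.** Takens [T] proved density in the $C^1$ topology. For $r\ge2$, the known results give the *existence* of a homoclinic point for each saddle. This is due to Pixton [P] on the sphere and to Oliveira [O] on the torus. Xia [X2] announced it for maps isotopic to the identity, using flux. Le Calvez and Sambarino [LS] proved it in general, by an argument that may change the flux.

Mather [M] showed that generically $\overline{W^s(p)}=\overline{W^u(p)}$. Whether homoclinic points are dense in this *instability set* is raised in Franks' survey [F3, §6].

**Periodic points.** Asaoka and Irie [AI] proved $C^\infty$-generic density of periodic points for Hamiltonian diffeomorphisms. Cristofaro-Gardiner, Prasad and Zhang [CPZ] and Edtmair and Hutchings [EH] extended this to *rational* Hamiltonian isotopy classes, and hence to the space of all area-preserving maps. These proofs use embedded contact homology or periodic Floer homology. They do not relate the periodic orbits they create to a given saddle.

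Edtmair and Hutchings ask which Hamiltonian isotopy classes have the generic density property. By work of Herman, the class of a Diophantine translation of the torus does not [EH, §1.1]. Rationality is also assumed in the recent extension to stable hypersurfaces [CEP].

### New results

The main new tool is a local connecting lemma.

**Theorem A.** *Let $f$ be a $C^\infty$ area-preserving diffeomorphism and $p$ a saddle with orbit $O$. Let $\Gamma$ be an unstable branch of $p$ containing a transverse homoclinic point. Let $U$ be an open set that meets $\Gamma$ and misses $O$. Then there is a smooth function $H\ge0$ supported in $U$, with Hamiltonian flow $\varphi_t$, having the following property. For every $\tau>0$ there is $t\in[0,\tau]$ such that the stable and unstable manifolds of $O$ for $f\circ\varphi_t$ intersect in $U$.*

A *Hamiltonian isotopy class* is a set $\Phi=f_0\circ\mathrm{Ham}(S,\omega)$ of $C^\infty$ area-preserving maps. Fix $1\le r\le\infty$. Let $\mathcal X$ be either $\mathrm{Diff}^r_\omega(S)$ or the closure in it of a class $\Phi$; for $r=\infty$ this closure is $\Phi$. The space $\mathcal X$ is Baire. Smooth maps are dense in $\mathrm{Diff}^r_\omega(S)$ by [Z2].

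**Theorem B.** *For generic $f\in\mathcal X$, every saddle $p$ satisfies*
$$\mathcal H(p)=\overline{W^s(p)}=\overline{W^u(p)}.$$

**Theorem C.** *If $\gamma\ne1$, then for generic $f\in\mathcal X$ both the saddles and the transverse homoclinic points are dense in $S$. If $\gamma=1$, a generic $f\in\mathcal X$ either has this property or has no periodic point.*

**Corollary D.** *Let $f\in\mathcal X$ be arbitrary, $p$ a saddle, and $z\in\overline{W^s(p)\cup W^u(p)}$. Arbitrarily close to $f$ in $\mathcal X$ there is a map for which $z$ is a transverse homoclinic point of the continuation of $p$.*

To my knowledge, Theorem B and Corollary D are new for $r\ge2$ on every surface, and Theorem C is new for irrational classes when $r\ge 2$. Theorem C answers the question of Edtmair and Hutchings for $\gamma\neq1$. Since generic elements of $\mathrm{Diff}^r_\omega(\mathbb T^2)$ have periodic points [LS], it also gives a proof of the smooth closing lemma in $\mathrm{Diff}^r_\omega(S)$ without Floer homology.

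Density in Theorem B refers to the topology of $S$. Poincaré's conjecture also has a stronger form, stated in [X1], which asks for a homoclinic point on every subarc of $W^u(p)$. We do not prove that form.

### The idea

Suppose that an arc $J$ of $\Gamma$ misses $W^s(p)$. A recurrence argument in the spirit of [M] shows that pieces of the invariant manifolds cut out regions of arbitrarily small area adjacent to $J$. As in [AI], we perturb by a nonnegative Hamiltonian. If no homoclinic orbit ever meets its support, the corners of such a region stay fixed while its stable sides move by a Hamiltonian of one sign. A generating-function inequality shows that this can last only for a time bounded by the area of the region.

Our sign convention is $\iota_{X_H}\omega=dH$. For $\omega=dx\wedge dy$ this gives $X_H=(\partial_yH,-\partial_xH)$.

## 2. An area inequality in the plane

We first recall the graph selector of Sikorav and Chaperon.

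**Lemma 2.1.** *Let $L_0\subset\mathbb R^2$ be the image of the $x$-axis under a compactly supported Hamiltonian diffeomorphism. Let $L_t$, $0\le t\le\tau$, be its image under the flow of a smooth compactly supported Hamiltonian $M_t$. Let $\mathcal A_t$ be the primitive of $y\,dx$ on $L_t$ that vanishes near the left end. Then there is a Lipschitz function $s(t,x)$ such that, for almost every $(t,x)$,*
$$z=(x,\partial_xs)\in L_t,\qquad s=\mathcal A_t(z),\qquad \partial_ts=-M_t(z).$$

*Proof.* Close up the $x$-axis to a long circle. By Sikorav's theorem [S], the curves $L_t$ have a smooth family of generating functions $\mathcal F_t(x,\xi)$, quadratic at infinity. Normalize them so that the critical values in $\xi$ are the values of $\mathcal A_t$ above $x$. The min-max critical value $s(t,x)$ of $\mathcal F_t(x,\cdot)$ is Lipschitz [C, V].

By Sard's theorem, for almost every $(t,x)$ the curve $L_t$ is transverse to the vertical line over $x$. Near such a point, $\mathcal A_t$ has finitely many smooth branches $s_i(t,x)$. They satisfy $(x,\partial_xs_i)\in L_t$ and the Hamilton–Jacobi equation $\partial_ts_i+M_t(x,\partial_xs_i)=0$. At each nearby point, $s$ equals one of the $s_i$. Finally, $ds=ds_i$ almost everywhere on $\{s=s_i\}$. ∎

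Fix $\delta>0$ and a smooth function $h\ge0$, supported in $(-\delta,\delta)$ and equal to $1$ near $0$. Put
$$H(x,y)=h(x)h(y),\qquad J=(-\delta,\delta)\times\{0\}.\tag{1}$$
There is $\tau_0>0$ such that the flow of $H$ satisfies $\varphi_t(x,0)=(x,-th'(x))$ for $0\le t\le\tau_0$.

**Lemma 2.2.** *Let $\Omega\subset\{y>0\}$ be a bounded simply connected domain that contains $(-\delta,\delta)\times(0,\varepsilon)$ for some $\varepsilon>0$. Let $0<\tau\le\tau_0$. Let $K_t$, $0\le t\le\tau$, be a smooth Hamiltonian supported in a compact subset of $\{y>0\}$, and let $\theta_t$ be the flow of $-K_t$. If*
$$K_t\ge H\quad\text{on }\theta_t\big(\partial\Omega\cap\{y>0\}\big)\quad\text{for all }t,$$
*then $\operatorname{area}(\Omega)\ge\tau$.*

*Proof.* Fix $\eta>0$. Both $H$ and $K_t$ vanish on the axis outside $J$. Hence $(H-K_t)\circ\theta_t\le0$ on the compact set $\partial\Omega\setminus J$.

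The union of $\Omega$, $J$ and the mirror image of $\Omega$ is a simply connected domain. Take a Riemann map from the unit disc onto it that commutes with reflection. The image of an upper semicircle of radius close to $1$ is a smooth arc in $\Omega$, with endpoints on $J$ near its two ends. This arc lies as close as we wish to $\partial\Omega\setminus J$.

Substitute this arc for the segment of the axis between its endpoints, and round the two corners. We obtain a smooth embedded line $L\subset\{y\ge0\}$ with
$$H-K_t\le\eta\ \text{ on }\theta_t(L),\qquad \alpha:=\int_Ly\,dx\le\operatorname{area}(\Omega)+\eta .$$

Choose $b$ so that $\Omega$ and all the supports lie in $\{x<b\}$. Modify $L$ by a bump of area $\alpha$ below the interval $(b+1,b+2)$. The resulting line $L_0$ satisfies $\int_{L_0}y\,dx=0$. It is therefore the image of the axis under a compactly supported Hamiltonian diffeomorphism.

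The isotopy $L_t=\varphi_t\theta_t(L_0)$ is generated by $M_t=(H-K_t)\circ\varphi_t^{-1}$, and $M_t\le\eta$ on $L_t$. Since $\theta_t$ preserves the upper half-plane, the part of $L_t$ over $x\le b+1$ lies in $\{y\ge-th'(x)\}$.

Take $s$ from Lemma 2.1 and put $v(t,x)=s(t,x)+th(x)$. Almost everywhere on $\{x\le b+1\}$ we have
$$\partial_xv\ge0,\qquad \partial_tv\ge h(x)-\eta .$$
Moreover, $v=0$ for $x\ll0$ and $v=\alpha$ for $b<x<b+1$. Since $v$ is Lipschitz, it follows that $0\le v(t,0)\le\alpha$ and
$$(1-\eta)\tau\le v(\tau,0)-v(0,0)\le\alpha\le\operatorname{area}(\Omega)+\eta .$$
Let $\eta\to0$. ∎

## 3. Proof of Theorem A

If $W^s(O)\cap W^u(O)$ already meets $U$, take $H=0$. Assume that it does not, and fix $w\in\Gamma\cap U$. Then $w\notin W^s(O)$.

### Step 1. A rectangle

Let $m\geq 1$ be minimal with $f^m(\Gamma)=\Gamma$, and put $g=f^m$. Then $g$ fixes $p$ and preserves its four branches. Let $a\in\Gamma$ be a transverse homoclinic point, lying on the stable branch $\Gamma^s$. After replacing $a$ by an iterate, $w$ is interior to the arc $B\subset\Gamma$ from $g^{-1}(a)$ to $a$.

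Choose area-preserving coordinates near $B$ in which $w$ is the origin and a slightly longer arc $B'\subset\Gamma$ is a segment of the $x$-axis.

The $f$-orbit of $w$ meets $\Gamma$ only in the points $g^j(w)$. So a small arc of $\Gamma$ around $a$ misses this orbit. By the inclination lemma, the forward iterates of this arc contain arcs that are disjoint from $B'$ and converge to $B'$ in the $C^1$ topology. Together with $B$ and two short arcs of $\Gamma^s$ through the endpoints of $B$, they bound closed rectangles converging to $B$. After rotating the coordinates by $\pi$ if necessary, infinitely many of these rectangles lie in $\{y\ge0\}$.

Let $\Lambda$ be the $\omega$-limit set of $w$ under $f$. If $p\notin\Lambda$, then $\Lambda\cap B=\emptyset$, because $\Lambda$ is closed and invariant. We may therefore choose one of the rectangles, $R$, so that it misses $O$, and also misses $\Lambda$ if $p\notin\Lambda$. Let $T\subset\Gamma$ be its top side. By construction, $T$ misses the orbit of $w$.

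We claim:
$$\text{for every }k\ge1,\text{ the sequence }(g^{kj}(w))_{j\ge0}\text{ is not contained in }R.\tag{2}$$
If $p\in\Lambda$, this sequence accumulates at a point of $O$, which is outside $R$. If $p\notin\Lambda$, all its accumulation points are outside $R$. This proves (2).

### Step 2. The perturbation

Put
$$E=\{p\}\cup\bigcup_{j\ge0}g^{-j}(B\cup T).$$
This is the union of the unstable arc from $p$ to $a$ and finitely many arcs $g^{-j}(T)$. It is compact, and $E\subset g(E)$.

Let $A$ be a compact arc of $\Gamma^s\cup\{p\}$ that starts at $p$ and contains both stable sides of $R$. Then $\partial R\subset E\cup A$. The arcs $A_n=g^{-n}(A)$ increase with $n$.

The three sets
$$T,\qquad \bigcup_{j\ge1}f^{-j}(E),\qquad \bigcup_{j\ge0}f^j(A)$$
are compact and do not contain $w$. Choose a square $Q=[-\delta,\delta]^2\subset U$ disjoint from them, with $Q\cap\{y>0\}\subset\operatorname{int}R$. Define $H$ and $J$ by (1). Then $E\cap Q=\overline J$, and $\overline J$ misses every $A_n$.

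Put $f_t=f\circ\varphi_t$. The backward orbits of points of $E$ and the forward orbits of points of $A$ are the same for $f_t$ as for $f$. Hence
$$E\subset W^u(p,f_t),\qquad A\subset W^s(p,f_t)\qquad\text{for all }t.\tag{3}$$

### Step 3. Regions of small area

Let $\Omega_n$ be the component of $S\setminus(E\cup A_n)$ that contains $(-\delta,\delta)\times(0,\varepsilon)$ for small $\varepsilon$. These domains decrease with $n$, lie in $\operatorname{int}R$, and have $w$ in their closures.

The endpoints of $g^{-j}(T)$ lie in $A_j$. So $E\cup A_n$ is connected for large $n$. Since it contains $\partial R$, the domain $\Omega_n$ is then simply connected.

We claim that
$$\operatorname{area}(\Omega_n)\longrightarrow0.\tag{4}$$
Otherwise $C=\bigcap_n\Omega_n$ has positive area. By Poincaré recurrence, $g^k(C)$ meets $C$ for some $k\ge1$. The connected set $g^k(\Omega_{n+k})$ then meets $\Omega_n$. It misses $g^k(E)\cup A_n$, which contains $E\cup A_n$. Therefore
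$$g^k(\Omega_{n+k})\subset\Omega_n\qquad\text{for all }n.$$
By induction, $g^{kj}(\Omega_{kj})\subset R$ for all $j$. Taking closures gives $g^{kj}(w)\in R$, contrary to (2). This proves (4).

### Step 4. The motion of the stable arcs

It suffices to treat $\tau\le\tau_0$. Suppose that for every $t\in[0,\tau]$, the invariant manifolds of $O$ for $f_t$ do not intersect in $U$.

Fix a large $n$ and put $N=mn$. The isotopy $\Psi_t=f_t^{-N}\circ f^N$ carries $A_n$ to the arc
$$A_n(t)=f_t^{-N}(A)\subset W^s(p,f_t).$$
Since $f_t^{-1}=\varphi_{-t}\circ f^{-1}$, the chain rule shows that $\Psi_t$ is the flow of $-G_t$, where
$$G_t=\sum_{j=0}^{N-1}H\circ f_t^j\ \ge\ H.\tag{5}$$

Let $Z$ be the set of points $z$ such that $z\in A_n(t)$ and $f_t^j(z)\in\operatorname{supp}H$ for some $t\in[0,\tau]$ and some $0\le j<N$. This set is compact.

The set $Z$ misses $A$, because forward orbits of points of $A$ avoid $Q$. It also misses $E$: by (3), a point of $Z\cap E$ would be a homoclinic point for some $f_t$ whose orbit meets $U$. Consequently $Z\cap R$ is a compact subset of $\operatorname{int}R\setminus E$.

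Choose a smooth function $\chi$, supported in $\operatorname{int}R\setminus E$ and equal to $1$ near $Z\cap R$. Put $K_t=\chi G_t$, and let $\theta_t$ be the flow of $-K_t$. Near a point of $A_n(t)\setminus Z$, the function $G_t$ vanishes identically. Thus $K_t=G_t$ near every point of $A_n(t)\cap R$.

We now verify the hypothesis of Lemma 2.2. Let $z\in\partial\Omega_n\cap\{y>0\}$. There are two cases.

* Suppose $z\in E$. Then $\theta_t(z)=z$ and $z\notin Q$, so $K_t(z)=H(z)=0$.
* Suppose $z\in A_n$. The path $\Psi_t(z)$ has zero velocity whenever it is outside $Z$, so it cannot cross $\partial R$. It therefore stays in $A_n(t)\cap R$ and equals $\theta_t(z)$. By (5), $K_t\ge H$ at $\theta_t(z)$.

Lemma 2.2 gives $\operatorname{area}(\Omega_n)\ge\tau$ for all large $n$. This contradicts (4) and proves Theorem A. ∎

## 4. Generic properties used below

Following [LS], let $\mathcal G$ be the set of smooth area-preserving maps with the following properties.

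* **(G1)** Every periodic point is hyperbolic, or is elliptic with eigenvalues that are not roots of unity.
* **(G2)** A stable and an unstable branch that intersect have a transverse intersection.
* **(G3)** Every elliptic periodic point lies in arbitrarily small discs bounded by finitely many arcs of the invariant manifolds of a saddle.

These properties are generic by Robinson [R] and Zehnder [Z1]. So is the Kupka–Smale property, which includes transversality of all intersections of stable and unstable manifolds. The perturbations needed are supported in discs, and hence are Hamiltonian. Thus all these properties are generic in each class $\Phi$.

We will also use two elementary Hamiltonian perturbations. A given periodic point can be made nondegenerate. A given intersection point of a stable and an unstable branch can be made transverse. In each case, one fixes the point and changes the derivative there slightly.

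**Theorem 4.1** (Mather; Koropecki–Le Calvez–Nassiri; Le Calvez–Sambarino). *Let $f\in\mathcal G$, and put $d=\max(0,2\gamma-2)$.*

1. *The four branches of a saddle have the same closure.*
2. *Let $K$ be an invariant finite union of continua, none of them a point. The boundary of a component of $S\setminus K$ contains no periodic point.*
3. *There are at least $d$ saddles. If there are more than $d$, every saddle has a transverse homoclinic point.*
4. *If there are exactly $d$ saddles, then $\gamma\ne0$, all periodic points are saddles, every branch is dense, and distinct branches are disjoint. If in addition $\gamma\ge2$, some power of $f$ is isotopic to the identity.*

Parts 1 and 2 come from [M, KLN] and are stated in [LS, §2.2]. Parts 3 and 4 are results 1.3–1.6 of [LS].

## 5. Creating homoclinic points without changing the flux

In [LS], the case of Theorem 4.1(4) is removed by changing the flux. We show that for $\gamma\ge2$ a Hamiltonian perturbation suffices. This section is needed only for the statements about a fixed class.

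**Proposition 5.1.** *Let $\gamma\ge2$. In every class $\Phi$, the maps with more than $d=2\gamma-2$ saddles form an open dense set.*

*Proof.* Openness is clear. Suppose that every map in a nonempty open set $\mathcal U\subset\Phi$ has at most $d$ saddles. Choose $f\in\mathcal U\cap\mathcal G$, and shrink $\mathcal U$ so that the $d$ saddles of $f$ persist throughout it.

No map in $\mathcal U$ has any further periodic point, or any intersection of a stable and an unstable branch. Indeed, either could be made persistent by a small perturbation. It would then occur in $\mathcal U\cap\mathcal G$, contrary to Theorem 4.1(4). Hence $\mathcal U\subset\mathcal G$, and Theorem 4.1(4) applies to *every* map in $\mathcal U$.

Choose $m$ so that $g=f^m$ is isotopic to the identity and preserves every branch. Its $d$ fixed points have index $-1$. The Nielsen class of contractible fixed points has total index $2-2\gamma=-d$, so it contains all of them. On any covering of $S$, we use the lift of $g$ obtained by lifting the isotopy. This lift commutes with deck transformations and fixes all lifts of the saddles.

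### Step 1. There are at least two periodic orbits

By Nielsen's theorem, $f$ is isotopic to a diffeomorphism $\sigma$ of finite order. The Lefschetz number of $f^j$ is $-d$ if $\sigma^j=\mathrm{id}$, and is $\#\mathrm{Fix}(\sigma^j)$ otherwise.

Suppose that the saddles form a single $f$-orbit. Then $\sigma^j$ has no fixed point unless $d$ divides $j$.

If the eigenvalues of this orbit are positive, then $\sigma$ has order $d$ and acts freely. The quotient is a closed orientable surface of Euler characteristic $-1$, which is impossible.

If they are negative, then $\sigma$ has order $2d$, and its only non-free orbit consists of the $d$ fixed points of $\sigma^d$. Thus $S\to S/\sigma$ is a cyclic covering branched over exactly one point. This is impossible too, since a small loop around that point is null-homologous in its complement.

### Step 2. A trapping set in a cyclic covering

We find an infinite cyclic covering $\hat S$ and a closed set $F\subset\hat S$ such that
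$$\hat g(F)\subset\operatorname{int}F.\tag{6}$$
The set $F$ will contain a neighborhood of one end of $\hat S$, called the upper end, and miss a neighborhood of the other.

Triangulate $S$ with mesh $\varepsilon$, and lift the triangulation to the universal abelian covering. Draw an arrow $\Delta\to\Delta'$ whenever the image of the closed triangle $\Delta$ under the lift of $g$ meets $\Delta'$. The quotient is a finite directed graph. Each directed cycle in it has a class in $H_1(S;\mathbb Z)$. These classes generate a rational polyhedral cone.

We claim that for small $\varepsilon$ this cone is not all of $H_1(S;\mathbb R)$. Otherwise there are finitely many periodic $\varepsilon$-pseudo-orbits whose classes are nonzero and positively span $H_1(S;\mathbb R)$.

Fix small discs around the saddles, independent of $\varepsilon$. None of these pseudo-orbits stays in one disc, since its class is nonzero. By hyperbolicity, we can replace each maximal segment inside a disc by a true orbit segment at distance $O(\varepsilon)$. All jumps now have size $O(\varepsilon)$ and occur outside a fixed neighborhood of the saddles. Move the orbit segments slightly so that all their points are distinct.

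There is then a Hamiltonian diffeomorphism $\rho$, which is the identity on a fixed neighborhood of the saddles and is $O(\varepsilon)$-close to the identity in $C^0$, such that these pseudo-orbits are orbits of $\rho\circ g$. To construct it, move the points across the jumps along short paths with no collisions at equal times. Extend this motion by a Hamiltonian vector field of norm $O(\varepsilon)$, supported in tiny discs around the moving points.

For small $\varepsilon$, the map $\rho\circ g$ has the same fixed points as $g$, all of index $-1$. But $0$ is interior to the convex hull of its rotation vectors. Franks [F2] proved that an area-preserving diffeomorphism homotopic to the identity, with this property and finitely many fixed points, has a fixed point of positive index. This contradiction proves the claim.

Hence some primitive class in $H^1(S;\mathbb Z)$ is nonnegative on all directed cycles. Let $\hat S$ be the associated cyclic covering. Give its triangles integer heights, so that the deck generator adds $1$. Along a directed path, the height can drop only by a bounded amount, as one sees by deleting cycles.

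Let $F$ be the union of the triangles of nonnegative height and all triangles reachable from them. If $z\in F$, every triangle containing $\hat g(z)$ lies in $F$. This proves (6). After enlarging $F$ slightly, we may assume that it has smooth boundary.

### Step 3. The orbit space

By Step 1, choose saddles $p,q$ in different $f$-orbits. Let $H$ be a smooth function equal to $1$ near $q$ and to $0$ near all other saddles. Let $\varphi_t$ be its flow, and put $f_t=f\circ\varphi_t$ and $g_t=f_t^m$. Choose $\tau>0$ so that $f_t\in\mathcal U$ and $\hat g_t(F)\subset\operatorname{int}F$ for $|t|\le\tau$.

Let $V_t$ be the open set of points whose $\hat g_t$-orbit meets both $F$ and its complement. The quotient $N_t=V_t/\hat g_t$ is a closed surface with an area form. It is obtained from the compact surface $F\setminus\operatorname{int}\hat g_t(F)$ by gluing $\partial F$ to its image.

A compactly supported isotopy carries $F$ to $\hat g_t(F)$, so $\chi(N_t)=0$. No component of $N_t$ is a sphere, since a sphere would lift to a compact open subset of $\hat S$. Hence every component of $N_t$ is a torus, and every component of $V_t$ is an open annulus.

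Choose a continuous function $u:V_t\to\mathbb R$ with $u\circ\hat g_t=u+1$. It is proper. On each component of $V_t$, it tends to $-\infty$ at one end and to $+\infty$ at the other. Suppose that $z_i\in V_t$ converge to $z\notin V_t$. Considering the times of entry into $F$ gives
$$u(z_i)\to-\infty\ \text{ if the orbit of }z\text{ misses }F,\qquad u(z_i)\to+\infty\ \text{ if it lies in }F.\tag{7}$$

### Step 4. Unstable branches become closed curves

Let $|t|\le\tau$, and let $W$ be an unstable branch, for $\hat g_t$, of a lifted saddle outside $F$. We claim that $W\subset V_t$.

First we show that $W$ meets $V_t$. The open set $\operatorname{int}F\setminus\hat g_t(F)$ has pairwise disjoint iterates. By the Borel–Cantelli lemma, almost every point in it visits each compact set only finitely often, and so tends to the upper end.

Thus, for every $L$, there is a nonempty open subset of $S$ whose lifts rise by more than $L$ under some iterate. The projection of $W$ is dense, so it meets all these sets. Also, $W$ lies in a deck translate of $F$, so it is bounded below. Hence $W$ is unbounded above. It therefore meets $F$, and so meets $V_t$.

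Now suppose $W\not\subset V_t$. Since $W\setminus V_t$ is closed in $W$ and invariant, a component $\ell$ of $W\cap V_t$ is an arc with two endpoints in $W$. The orbits of these endpoints miss $F$. By (7), $u\to-\infty$ at both ends of $\ell$. So $\ell$ separates the annulus containing it, and $u$ is bounded above on one of the two sides. Call that side $\Theta$.

By density, some lifted stable branch meets $\Theta$. Its saddle lies in $\operatorname{int}F$. Follow this branch from $\Theta$ toward its saddle, up to the first point outside $V_t$. The orbit of that point lies in $F$, so $u\to+\infty$ along the way. The stable branch must therefore meet $\ell$. This contradicts the disjointness of branches and proves the claim.

It follows that $W$ projects to an essential simple closed curve in $N_t$, whose full preimage is $W$. Distinct branches give disjoint curves.

### Step 5. An annulus loses all its area

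Fix an unstable branch of $p$ and one of $q$. The lifts of each are dense in $\hat S$, and lifts based in $F$ do not meet $V_0$. Step 4 therefore gives two dense families of pairwise disjoint essential curves in $N_0$, one from $p$ and one from $q$.

In a torus component, we can choose arbitrarily many curves that alternate between the two families. So some annulus of area less than $\tau$ is bounded by one curve from each family. Let $\hat p,\hat q\notin F$ be the corresponding saddles.

The surfaces $N_t$ form a smooth bundle over $[-\tau,\tau]$. By Step 4, the two curves continue as disjoint smooth curves for all these $t$. The annulus continues too, and its area $a(t)$ is positive.

The annulus lifts to an invariant strip between the two branches. Choose a path $\xi_t$, continuous in $t$, that runs from $\hat p$ along its branch, crosses the strip along the lift of a simple arc, and follows the other branch to $\hat q$. As a chain, $\hat g_t\xi_t-\xi_t$ bounds a fundamental domain of the strip.

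Let $\lambda$ be a primitive of $\omega$ on the noncompact surface $\hat S$. The form $\hat g_t^*\lambda-\lambda$ is closed, so Stokes' theorem gives
$$\pm a(t)=\int_{\xi_t}(\hat g_t^*\lambda-\lambda)=\int_{\xi_0}(\hat g_t^*\lambda-\lambda),$$
with a sign independent of $t$.

We have $\partial_tg_t=X_{G_t}\circ g_t$, where $G_t=\sum_{j=1}^mH\circ f_t^{-j}$. This function vanishes near $p$ and equals a positive integer $\nu$ near $q$. Since
$$\partial_t(\hat g_t^*\lambda)=\hat g_t^*\,d\big(G_t+\lambda(X_{G_t})\big),$$
we obtain $a(t)=a(0)\pm\nu t$. As $a(0)<\tau$, this is negative at one end of $[-\tau,\tau]$, a contradiction. ∎

Together with Theorem 4.1(3) and (4), this gives the following statement in every genus.

**Corollary 5.2.** *For generic $f$ in any class $\Phi$, every saddle has a transverse homoclinic point.*

## 6. Proofs of Theorem B and Corollary D

**Proposition 6.1.** *Let $f\in\Phi$, let $p$ be a saddle, and let $U$ be an open set meeting $W^s(p)\cup W^u(p)$. Arbitrarily $C^\infty$-close to $f$ in $\Phi$ there is a map for which the continuation of $p$ has a transverse homoclinic point in $U$.*

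*Proof.* The hypothesis persists under perturbation. By Corollary 5.2, we may assume that $f\in\mathcal G$ and that an unstable branch $\Gamma$ of $p$ contains a transverse homoclinic point $a$. By Theorem 4.1(1), $\Gamma$ meets $U$.

Apply the rectangle construction of Section 3, Step 1, at a point of $\Gamma\cap U$ that is not an iterate of $a$. It gives a rectangle $R_0$ that misses the orbit $O$ of $p$, has its sides in $W^s(p)$ and $W^u(p)$, and has transverse corners. The top sides of thinner rectangles show that $\Gamma$ meets $U\cap\operatorname{int}R_0$.

Apply Theorem A to an open set that meets $\Gamma$ and has closure in $U\cap\operatorname{int}R_0$. After an arbitrarily small perturbation, this set contains a point $z\in W^s(p')\cap W^u(p'')$ with $p',p''\in O$. Perturb again so that this intersection is transverse, and then so that the map is Kupka–Smale. The rectangle persists, still contains $z$, and still misses $O$.

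The manifold $W^s(p')$ meets $\partial R_0$. If $p'\ne p$, it must meet an unstable side, so it intersects $W^u(p)$ transversally. Write $p'=f^i(p)$. The images of this intersection give a cycle of transverse connections
$$p\to f^i(p)\to f^{2i}(p)\to\dots\to p.$$
Hence $p'$ is homoclinically related to $p$. The same argument with the stable sides applies to $p''$. By the inclination lemma, $z$ is a limit of transverse homoclinic points of $p$. ∎

*Proof of Theorem B.* Fix $n\ge1$ and a member $U$ of a countable basis of $S$. On an open dense subset of $\mathcal X$, all fixed points of $f^n$ are hyperbolic or elliptic. They are then finite in number and have local continuations of the same type.

Consider one saddle $p$ among them, over a small open subset of $\mathcal X$. One possibility is that its invariant manifolds miss $U$ throughout this subset. Otherwise they meet $U$ for some smooth map in it, which we take in $\Phi$ when $\mathcal X$ is the closure of $\Phi$. Proposition 6.1 then gives a smaller open set on which $p$ has a transverse homoclinic point in $U$.

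Treat the finitely many saddles in turn. We obtain an open dense set of maps for which every saddle fixed by $f^n$, whose invariant manifolds meet $U$, has a transverse homoclinic point in $U$.

Intersect these sets over $n$ and $U$. For $f$ in the intersection, $W^s(p)\cup W^u(p)\subset\mathcal H(p)$ for every saddle $p$. The inclusion $\mathcal H(p)\subset\overline{W^s(p)}\cap\overline{W^u(p)}$ always holds. ∎

*Proof of Corollary D.* Approximate $f$ by a smooth map as above, and apply Proposition 6.1 to a small ball around $z$. Then conjugate by a Hamiltonian diffeomorphism that moves the resulting homoclinic point to $z$. This diffeomorphism can be chosen to tend to the identity in $C^\infty$ as the ball shrinks. ∎

## 7. Proof of Theorem C

We follow the strategy used in [FL, X1] to prove density of the union of the stable manifolds, taking care that the perturbation is Hamiltonian. We need two known facts.

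**Aperiodic continua** (Koropecki [K]). Let $X\ne S$ be a continuum, invariant under an area-preserving map and containing no periodic point. Then $X$ is *annular*: it has arbitrarily small open annular neighborhoods $\mathbb A$ such that $\mathbb A\setminus X$ consists of two annuli, one at each end.

**Rational rotation.** Consider an area-preserving diffeomorphism of an open annulus of finite area, isotopic to the identity. Suppose that its angular displacement is bounded and its mean rotation number is rational. Then it has a periodic point.

To recall the proof of the second fact, pass to an iterate and a lift with mean rotation number zero. If positive and negative rotation numbers both occur on sets of positive area, there are positively and negatively returning discs, and [F1, Theorem 2.1] gives a fixed point. Otherwise the rotation number vanishes almost everywhere. The lift then has a recurrent point by Atkinson's lemma [A], and hence a fixed point by Brouwer's theorem.

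### Step 1. Choice of a generic map

We first work in a class $\Phi$ with the $C^\infty$ topology. For each basic open set in $S$, the maps with a nondegenerate periodic point in it form an open subset of $\Phi$. A generic $f$ avoids the boundaries of all these subsets. Since any periodic point can be made nondegenerate, such an $f$ has the following property:

> $(*)$ If an open set $V$ contains no periodic point of $f$, and $C\subset V$ is compact, then no map in $\Phi$ sufficiently near $f$ has a periodic point in $C$.

Let $f\in\mathcal G\cap\Phi$ satisfy $(*)$ and the conclusion of Theorem B. Assume that $f$ has a periodic point; by Theorem 4.1, this is automatic when $\gamma\ne1$.

Suppose that an open disc $U$ contains no periodic point. Transverse homoclinic points are limits of saddles. So Theorem B implies that $U$ misses every branch.

### Step 2. An invariant annulus

By recurrence, $\bigcup_jf^j(U)$ has finitely many components. We claim that its closure $Y$ contains no periodic point.

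Let $p$ be a saddle, and let $K$ be the closure of the invariant manifolds of its orbit. The disc $U$ lies in a component of $S\setminus K$, and this component is periodic. Theorem 4.1(2) shows that $p\notin Y$.

If an elliptic point belonged to $Y$, some component of $\bigcup_jf^j(U)$ would accumulate on it. By (G3), that component would meet a branch, which is impossible. This proves the claim.

Let $X$ be the component of $Y$ containing $U$. It is invariant under a power of $f$, and $X\ne S$. So it is annular. Choose a neighborhood $\mathbb A$ as above, disjoint from $Y\setminus X$.

Let $V$ be the component of $\operatorname{int}X$ containing $U$, and let $k$ be its period. A Jordan curve in $V$ that bounds a disc in $\mathbb A$ bounds one in $V$. Thus $V$ is a disc or an essential annulus in $\mathbb A$. It is not a disc, since $f^k$ would then have a fixed point in it by Brouwer's theorem.

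Also, $f^k$ preserves each end of $V$. Otherwise the Lefschetz theorem, applied to the end compactification, would give a fixed point in $V$. So $f^k|_V$ is isotopic to the identity.

### Step 3. A Hamiltonian twist

Choose smooth closed essential annuli $C\subset V$ and $C'\subset\mathbb A\setminus X$. Let $H$ be a smooth function supported in $\mathbb A$, locally constant outside $C\cup C'$, and equal to $1$ between $C$ and $C'$. Its flow $\varphi_t$ is supported in $C\cup C'$. Since $C'$ misses $Y$, the map $f_t=f\circ\varphi_t\in\Phi$ satisfies
$$f_t^k|_V=f^k\circ\varphi_t|_V.$$

Measure angular displacement with a closed one-form $\vartheta$ generating $H^1(\mathbb A;\mathbb Z)$. The displacement of $f_t^k$ on $V$ is bounded, because $X$ is compact in $\mathbb A$. Composition with $\varphi_t$ changes the integral of the displacement by
$$t\int_C\vartheta(X_H)\,\omega=\pm t.$$

The mean rotation number is therefore rational for arbitrarily small $t$. For these $t$, the map $f_t$ has a periodic point in $V$. Its orbit must meet $C$, since $f$ has no periodic point in $V$. This contradicts $(*)$.

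Hence the periodic points of $f$ are dense. By (G3) and Theorem B, each of them is a limit of transverse homoclinic points. So transverse homoclinic points, and therefore saddles, are dense.

### Step 4. General $\mathcal X$

For a basic open set $U\subset S$, having a transverse homoclinic point in $U$ is an open condition in $\mathcal X$. If $\gamma\ne1$, this condition is dense, by smooth approximation and the result just proved.

If $\gamma=1$, it is dense in the open set of maps that have a nondegenerate periodic point. A generic map outside that open set has no periodic point.

Intersecting over $U$ proves Theorem C. ∎
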